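\documentclass[twoside,reqno,12pt]{amsart}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\n}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Absolute continuity for periodically driven crystals]{Absolute continuity of the quasi-energy spectrum for Schr\"odinger operators with space-time periodic electromagnetic potentials}
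\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation in $\R^d$, in any dimension, with smooth magnetic and electric potentials that are periodic in space and in time. We prove that for almost every driving frequency the monodromy operator has purely absolutely continuous spectrum and every state propagates ballistically. The potentials may have any size, and the frequency need not be large. This extends theorems of Thomas and Sobolev from static to periodically driven crystals. The proof continues the frequency into the complex plane, where the equation admits a Carleman estimate with a weight that is linear in time and space.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}
\label{sec:intro}

The subject of this paper is the spectral theory of a Schr\"odinger equation whose lower order coefficients, a magnetic and an electric potential, are periodic both in space and in time. Physically, such an equation describes an electron in a crystal illuminated by a laser, or an atom in a shaken optical lattice. In a static crystal no state remains localized. In tight-binding models, however, a periodic force can stop all transport, an effect known as dynamic localization \cite{DK}. We ask whether driving can create bound states or singular spectrum for the continuum equation.

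To formulate the question, let $\Gamma\subset\R^d$, $d\ge1$, be a lattice. We write $X=\R^d/\Gamma$, $\T=\R/2\pi\Z$, $Q=\T\times X$, and $D=-i\p$. Given a \textit{magnetic potential} $A\in C^\infty(Q,\R^d)$, an \textit{electric potential} $V\in C^\infty(Q,\R)$, and a \textit{driving frequency} $\omega>0$, we consider
\begin{equation}
\label{eq:schr}
i\p_tu=\big(D_x-A(\omega t,x)\big)^2u+V(\omega t,x)u,\qquad (t,x)\in\R\times\R^d.
\end{equation}

\begin{defn}
The monodromy operator of \eqref{eq:schr} is the unitary operator $U_\omega$ on $L^2(\R^d)$ that sends $u|_{t=0}$ to $u|_{t=2\pi/\omega}$. Its spectrum is called the quasi-energy spectrum.
\end{defn}

Sagiv and Weinstein list the nature of this spectrum as an open problem for driven two-dimensional crystals \cite[Subsection 1.4]{SW1}, and they point out in \cite{SW2} how little is known about it in general dimension. Our main theorem answers the question in all dimensions, for almost every frequency.

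\begin{thm}
\label{thm:main}
Let $d\ge1$, $A\in C^\infty(Q,\R^d)$, and $V\in C^\infty(Q,\R)$. For all $\omega>0$ outside a set of Lebesgue measure zero the following statements hold.
\begin{enumerate}
\item[(i)] The spectrum of $U_\omega$ is purely absolutely continuous.
\item[(ii)] If $\|f\|_{L^2(\R^d)}=1$, then the distribution of $x/n$ under the measure $|U_\omega^nf|^2dx$ converges weakly, as $n\to\infty$, to a probability measure with no atom at the origin. In particular,
\[
\lim_{c\to0}\ \limsup_{n\to\infty}\int_{|x|\le cn}|U_\omega^nf|^2\,dx=0.
\]
\end{enumerate}
\end{thm}

There is no restriction on the lattice or on the size of $A$ and $V$. Uniform alternating fields, shaken lattices, and light waves commensurate with $\Gamma$ are all allowed. When the potentials do not depend on time, part (i) reduces to the smooth case of the theorems of Thomas \cite{Th} and Sobolev \cite{So}. We stress that the exceptional set of frequencies depends on $A$ and $V$, and that we do not prove it to be empty.

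The static argument does not carry over directly. It needs the Bloch fibers to have compact resolvent, so that their eigenvalues are analytic in the quasimomentum. For \eqref{eq:schr} the fibers typically have dense spectrum. When $d\ge2$, compactness fails even at complex quasimomenta, because the symbol remains bounded along an unbounded set of Fourier modes.

\subsection{Previous literature}

Results on periodic Schr\"odinger operators fall into a static and a time-dependent group.

In the static case, Thomas \cite{Th} proved absolute continuity for electric potentials by making the quasimomentum complex. Magnetic potentials were treated by Birman and Suslina \cite{BS} in the plane and by Sobolev \cite{So} in higher dimensions; see also \cite{KL} and the survey \cite{Ku}. Ballistic motion was established by Asch and Knauf \cite{AK}. The estimate of Thomas is a periodic counterpart of the limiting Carleman estimates used in inverse problems \cite{DKSU}, and Krupchyk and Uhlmann \cite{KU} extended it to conformally transversal metrics.

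In the time-dependent case, the operator framework is due to Howland \cite{Ho1} and Yajima \cite{Ya}. Most later work concerns a single fiber, that is, the equation on a torus. Howland \cite{Ho2} excluded absolutely continuous spectrum for systems with growing gaps, Wang \cite{Wa} studied a resonant example on the circle, and Eliasson and Kuksin \cite{EK} proved reducibility for small analytic potentials and most frequencies. Bourgain \cite{Bo} showed that Sobolev norms grow more slowly than any power of time. This bound was extended in \cite{De,BM}, and to magnetic perturbations in \cite{BLM}. On $\R^d$, the papers \cite{SW1,SW2} give effective gaps and near invariance of spectral subspaces under slow and weak forcing. We know of no published theorem that determines the spectral type of $U_\omega$ for general time-dependent potentials.

\subsection{Outline for the proof of Theorem \ref{thm:main}}

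The first ingredient is a Carleman estimate, which has a parallel in the work of Liu, Saksala, and Yan \cite{LSY} on an inverse problem for the wave equation. They conjugate by a weight $\beta t+x_1$ that is linear in time and space, and keep its slope free. They absorb a time-dependent first order term into the amplitude by solving a $\overline\p$-equation, and finally use analyticity to pass from a small range of parameters to all of them.

For \eqref{eq:schr} a similar scheme becomes available at imaginary frequency. The antisymmetric part of the conjugated operator is then a space-time vector field $\p_\theta+2b\cdot\nabla_x$, where $\theta=\omega t$ and the slope $b$ is free. We choose $b$ so that the orbits in $Q$ are closed, which creates a spectral gap, and long, which makes the resonant part of $A$ small. The rest of $A$ is removed by a $\overline\p$-equation. The use of a long lattice direction follows \cite{So,KL}. The resulting estimate, Proposition \ref{prop:carleman}, excludes flat bands in a range of energies when $\omega\in i\R_+$ is large. A subharmonicity argument then excludes them at all but countably many nonreal frequencies.

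The second ingredient takes us back to real frequencies. For almost every frequency the fibers have a basis of smooth eigenfunctions (Theorem \ref{thm:basis}). This auxiliary step combines the bound of \cite{BLM} with the elimination of double resonances known from Anderson localization \cite{FMSS}. Each eigenvalue then continues into a cone of complex frequencies, together with its group velocity (Theorem \ref{thm:continuation}). If the group velocity vanished on a set of positive measure, the Luzin--Privalov uniqueness theorem would make it vanish at complex frequencies too, and this would produce a flat band. Nonzero group velocity yields both parts of Theorem \ref{thm:main}.

Section \ref{sec:def} introduces the fiber operators. Section \ref{sec:carleman} contains the Carleman estimate and its consequences. In Section \ref{sec:solutions} we construct the eigenfunctions and continue them to complex frequencies, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main}.

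\section{Definition of the Floquet Operators}
\label{sec:def}

Adding a constant to $V$ multiplies $U_\omega$ by a phase, so we assume that $V\ge0$. We put $\theta=\omega t$ and $T=1/\omega$. For $T\in\C$ and $k\in\C^d$ we define the following operators on $Q$:
\begin{equation}
\label{eq:K}
H(k)=(D_x+k-A)^2+V,\qquad K(T,k)=D_\theta+TH(k),
\end{equation}
and $Z_j=\p_{k_j}H(k)=2(D_{x_j}+k_j-A_j)$, $j=1,\dots,d$.

Functions on $Q$ are expanded in the modes $e^{i(n\theta+\xi\cdot x)}$, where $n\in\Z$ and $\xi$ lies in the dual lattice $\Gamma^*$. Let $\cH=L^2(Q)$, with norm $\|\cdot\|$ and inner product $\n{\cdot,\cdot}$. Let $\cH^\sigma=L^2(\T;H^\sigma(X))$, with norm $\|\cdot\|_\sigma$, and let $\cD=\{u\in\cH^2:D_\theta u\in\cH\}$.

\begin{lem}
\label{lem:compact}
Let $(T_i,k_i)$ be a bounded sequence. If $u_i$ is bounded in $\cH^\sigma$ and $K(T_i,k_i)u_i$ is bounded in some $\cH^{\sigma'}$, then a subsequence of $u_i$ converges in $\cH^{\sigma-1}$.
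\end{lem}
\begin{proof}
The sequence $D_\theta u_i$ is bounded in $\cH^{\min(\sigma',\sigma-2)}$. Hence each Fourier coefficient of $u_i$ in $x$ is bounded in $H^1(\T)$, and so precompact in $L^2(\T)$. The modes with large $|\xi|$ are uniformly small in $\cH^{\sigma-1}$.
\end{proof}

Suppose first that $T>0$ and $k\in\R^d$. Let $W(\theta,\theta')$ be the propagator of $i\p_\theta u=TH(k)u$ on $L^2(X)$. By the usual energy estimates it is locally bounded on every $H^\sigma(X)$. Put $U(T,k)=W(2\pi,0)$. The Bloch transform $\tilde f(k,x)=\sum_{\gamma\in\Gamma}e^{-ik\cdot(x+\gamma)}f(x+\gamma)$ identifies $U_\omega$ with the direct integral of $U(T,k)$ over a fundamental domain $\mathcal B$ of $\Gamma^*$.

The formula
\begin{equation}
\label{eq:howland}
(e^{-itK}u)(\theta)=W(\theta,\theta-t)u(\theta-t)
\end{equation}
defines a unitary group on $\cH$ that preserves $C^\infty(Q)$, see \cite{Ho1,Ya}. Thus $K=K(T,k)$ is essentially self-adjoint on $C^\infty(Q)$, and its closure has the domain $\{u\in\cH:Ku\in\cH\}$. For $0\le\theta<2\pi$ and $n\in\Z$, formula \eqref{eq:howland} gives
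\begin{equation}
\label{eq:monodromy}
(e^{-2\pi inK}u)(\theta)=W(\theta,0)U(T,k)^nW(\theta,0)^{-1}u(\theta).
\end{equation}
In particular, $K$ has pure point spectrum exactly when $U(T,k)$ does. Moreover, $\psi\mapsto\psi|_{\theta=0}$ maps $\ker(K-\mu)$ bijectively onto $\ker(U(T,k)-e^{-2\pi i\mu})$.

We shall use the following special case of the main theorem of Bambusi, Langella, and Montalto \cite{BLM}, which allows perturbations of any order less than two.

\begin{thm}[\cite{BLM}]
\label{thm:BLM}
Let $B(t)$ be a family of symmetric first order differential operators on a flat torus $X$. Assume that the coefficients are smooth and bounded on $\R\times X$ together with all their derivatives. Then for every $\sigma\ge0$ and $\varepsilon>0$ the solutions of $i\p_tu=(-\Delta+B(t))u$ satisfy $\|u(t)\|_{H^\sigma}\le C_{\sigma,\varepsilon}\n{t}^\varepsilon\|u(0)\|_{H^\sigma}$ for all $t\in\R$.
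\end{thm}

By periodicity, this bounds $W(\theta,\theta')$ on $H^\sigma(X)$ by $C_\sigma\n{\theta-\theta'}$. Using \eqref{eq:howland}, and duality for $\sigma<0$, we get
\begin{equation}
\label{eq:growth}
\|e^{itK}\|_{\cH^\sigma\to\cH^\sigma}\le C_\sigma\n{t},\qquad \sigma,t\in\R.
\end{equation}
The constants may depend on $(T,k)$.

Suppose next that $T\in\C_-=\{\Im T<0\}$ and $k\in\C^d$. Then $|n+T|\xi|^2|\ge c(|n|+|\xi|^2)$, and the first order terms in $x$ are compact from $\cD$ to $\cH$. Therefore $K(T,k)-\mu\colon\cD\to\cH$ is a Fredholm operator of index zero, holomorphic in $(T,k,\mu)$. The set where it is not invertible is analytic, since it is locally the zero set of a determinant. Taking the imaginary part of $\n{(K-\mu)u,u}$ shows that $K(T,k)-\mu$ is injective for large $\Im\mu$. Hence $K(T,k)$ has compact resolvent. For real $k$ the same computation gives
\begin{equation}
\label{eq:lower}
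\spec K(T,k)\subset\{\Im\mu\le0\}.
\end{equation}
Finally, conjugation by $e^{i\theta}$ shows that all spectra are invariant under $\mu\mapsto\mu+1$.

\section{Carleman Estimates}
\label{sec:carleman}

In this section we prove an estimate at the imaginary frequency $\omega=i/h$, and deduce from it that there are no flat bands at most complex frequencies. Note that $K(T,k)-\mu$ is the conjugate of $K(T,0)$ by the function $e^{i(k\cdot x-\mu\theta)}$. When $\Im k=b/h$ and $\Im\mu=-\beta/h$, this function has modulus $e^{-(\beta\theta+b\cdot x)/h}$. So we are dealing with the linear weight $\beta\theta+b\cdot x$.

\subsection{Carleman estimate at imaginary frequency}

\begin{prop}
\label{prop:carleman}
For every $M>0$ there exist $b\in\R^d$ and $h_0,C>0$ with the following property. If $0<h<h_0$ and $\Im\mu\ge-M/h$, then there is $\kappa\in\R^d$ such that
\begin{equation}
\label{eq:carleman}
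\|u\|\le C\|(K(-ih,\kappa+ib/h)-\mu)u\|,\qquad u\in\cD.
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1: The choice of the weight.}
Put $M_1=2\sqrt{M+2}+1$, and let $\gamma_1,\dots,\gamma_d$ be a basis of $\Gamma$. For an integer $\ell\ge2$ we set
\[
b=\frac1{4\pi\ell^d}\sum_{j=1}^d\ell^{j-1}\gamma_j.
\]
If $(n,\eta)\in\Z\times\Gamma^*$, then $m_j=\eta\cdot\gamma_j/2\pi$ are integers, and
\begin{equation}
\label{eq:gap}
n+2b\cdot\eta=\ell^{-d}\Big(n\ell^d+\sum_{j=1}^dm_j\ell^{j-1}\Big)\in\ell^{-d}\Z.
\end{equation}
Call a mode $(n,\eta)\ne0$ \textit{resonant} if \eqref{eq:gap} vanishes. If \eqref{eq:gap} vanishes and all $|m_j|<\ell$, then successive reduction modulo $\ell$ gives $m_1=\dots=m_d=n=0$. Hence every resonant mode has $\max_j|m_j|\ge\ell$.

We split $A=A_0+A_1+A_2$ in this proof. Here $A_0$ is the mean of $A$, $A_1$ collects the resonant Fourier modes, and $A_2$ collects the remaining ones. Since $A$ is smooth, $\|A_1\|_{L^\infty}$ decays faster than any power of $\ell$. We fix $\ell$ so large that
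\begin{equation}
\label{eq:ell}
|b|\le1,\qquad 2(M_1+1)\|A_1\|_{L^\infty}\le\tfrac14\ell^{-d}.
\end{equation}
Given $\mu$, we take $\kappa=A_0+sb$, with $0\le s\le|b|^{-2}$ chosen so that
\begin{equation}
\label{eq:kappa}
2b\cdot(\kappa-A_0)-\Re\mu\in\ell^{-d}\big(\Z+\tfrac12\big).
\end{equation}
From now on constants may depend on $M$ and $\ell$, but not on $h$ or $\mu$.

Write $\tilde A=A-\kappa$ and $\cP=i(K(-ih,\kappa+ib/h)-\mu)$. Then
\begin{equation}
\label{eq:P}
\cP=i\big[D_\theta+2b\cdot(D_x-\tilde A)-\Re\mu\big]+\big[h(D_x-\tilde A)^2+hV+\Im\mu-|b|^2/h\big],
\end{equation}
and both brackets are symmetric.

\textit{Step 2: A lower bound for the transport operator.}
For $\xi_0\in\R^d$ with $|h\xi_0|\le M_1$ we put $\zeta=h\xi_0+ib$ and
\[
\cP_{\xi_0}=iD_\theta+2\zeta\cdot(D_x-\tilde A)-i\Re\mu+\lambda,\qquad \lambda=\Im\mu-|b|^2/h-h|\xi_0|^2\in\R.
\]
We claim that
\begin{equation}
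\label{eq:model}
\|v\|\le C\|\cP_{\xi_0}v\|,\qquad v\in C^\infty(Q).
\end{equation}
By \eqref{eq:gap}, the symbol of the complex vector field $iD_\theta+2\zeta\cdot D_x$ has modulus at least $\ell^{-d}$ on the modes of $A_2$. Dividing Fourier coefficients, we obtain a smooth solution of the $\overline\p$-type equation
\[
(iD_\theta+2\zeta\cdot D_x)\Phi=2\zeta\cdot A_2
\]
with $\|\Phi\|_{L^\infty}\le C$. It follows that
\[
e^{-\Phi}\cP_{\xi_0}e^{\Phi}=\big[iD_\theta+2\zeta\cdot(D_x+\kappa-A_0)-i\Re\mu+\lambda\big]-2\zeta\cdot A_1.
\]
The bracket has constant coefficients. By \eqref{eq:gap} and \eqref{eq:kappa}, the imaginary part of its symbol has modulus at least $\frac12\ell^{-d}$. By \eqref{eq:ell}, the last term is bounded by $\frac14\ell^{-d}$. This gives \eqref{eq:model}.

\textit{Step 3: Localization in frequency.}
It is enough to bound $\|\cP u\|$ from below for $u\in C^\infty(Q)$ with $\|u\|=1$ and $\|\cP u\|\le1$. Taking the real part of $\n{\cP u,u}$ in \eqref{eq:P}, we find $\|h(D_x-\tilde A)u\|^2\le M+1+h$. Hence, for small $h$,
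\begin{equation}
\label{eq:apriori}
\|hD_xu\|^2\le M+2.
\end{equation}

Choose a real function $\chi\in C_0^\infty(\R^d)$, supported in the unit ball, with $\int\chi^2=1$. Put $\chi_{\xi_0}=\chi(h^{1/4}(D_x-\xi_0))$ and $dm=h^{d/4}d\xi_0$. Then $\int\|\chi_{\xi_0}v\|^2dm=\|v\|^2$ for all $v\in\cH$. By \eqref{eq:apriori}, the modes with $|h\xi|>M_1-1$ carry at most one quarter of $\|u\|^2$. Therefore
\begin{equation}
\label{eq:mass}
\int_{|h\xi_0|\le M_1}\|\chi_{\xi_0}u\|^2\,dm\ge\tfrac34.
\end{equation}
We also have $\|\chi(\cdot+h^{1/4}\eta)-\chi\|_{L^2(\R^d)}\le Ch^{1/4}|\eta|$. Expanding $g\in C^\infty(Q)$ in a Fourier series and using Minkowski's inequality, we deduce that
\begin{equation}
\label{eq:comm}
\int\|[g,\chi_{\xi_0}]v\|^2\,dm\le Ch^{1/2}\Big(\sum_{n,\eta}|\eta||\hat g(n,\eta)|\Big)^2\|v\|^2.
\end{equation}

With $g_0=|\tilde A|^2+i\operatorname{div}\tilde A+V$, a direct computation gives
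\begin{align*}
\cP-\cP_{\xi_0}&=h|D_x-\xi_0|^2-2h\tilde A\cdot(D_x-\xi_0)+hg_0,\\
[\cP,\chi_{\xi_0}]&=-2[\tilde A,\chi_{\xi_0}]\cdot(hD_x+ib)+h[g_0,\chi_{\xi_0}].
\end{align*}
The first operator has norm $\cO(h^{1/2})$ on the range of $\chi_{\xi_0}$. The second is controlled by \eqref{eq:apriori} and \eqref{eq:comm}. Combining these bounds with \eqref{eq:model} and \eqref{eq:mass}, we arrive at
\[
\tfrac34\le C\int_{|h\xi_0|\le M_1}\|\cP_{\xi_0}\chi_{\xi_0}u\|^2\,dm\le C\|\cP u\|^2+Ch^{1/2}.
\]
For small $h$ this is \eqref{eq:carleman}.
\end{proof}

\subsection{Absence of flat bands at complex frequencies}

Let $T\in\C_-$. We call $\mu\in\C$ a \textit{flat band} at $T$ if $\mu\in\spec K(T,k)$ for every $k\in\C^d$. The next proof adapts Vesentini's theorem on the subharmonicity of the spectral radius \cite{Ve}.

\begin{prop}
\label{prop:flat}
Flat bands exist for at most countably many $T\in\C_-$.
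\end{prop}

\begin{proof}
Let $\mathcal F$ be the set of pairs $(\omega,\mu)$ such that $\Im\omega>0$ and $\mu$ is a flat band at $1/\omega$. As an intersection of analytic sets, $\mathcal F$ is analytic \cite{Ch}. Its sections over each $\omega$ are discrete. Hence $\mathcal F$ is the union of a countable set of isolated points and a closed analytic set $Y$ of pure dimension one. We must show that $Y$ is empty.

Define $\rho(\omega)=\sup\{\Im\mu:(\omega,\mu)\in Y\}$, with $\sup\emptyset=-\infty$. By \eqref{eq:lower} we have $\rho\le0$. Since $Y$ is closed and invariant under $\mu\mapsto\mu+1$, the function $\rho$ is upper semicontinuous, and the supremum is attained whenever it is finite.

Suppose that it is attained at $(\omega_0,\mu_0)$. Near this point $Y$ is the zero set of a Weierstrass polynomial in $\mu$, all of whose roots equal $\mu_0$ when $\omega=\omega_0$. The mean of the roots is holomorphic in $\omega$. Its imaginary part is a harmonic minorant of $\rho$ that equals $\rho$ at $\omega_0$. So $\rho$ has the local sub-mean value property, and it is either subharmonic or identically $-\infty$.

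Fix $M>0$ and put $w(\omega)=\rho(\omega)+M\Im\omega$. Then $w\le M|\omega|$, and $\limsup w\le0$ at every real point. Proposition \ref{prop:carleman} gives $w(i/h)\le0$ for $h<h_0$, so $w$ is bounded above on the positive imaginary axis. The Phragm\'en--Lindel\"of principle \cite[Section 2.3]{Ra}, applied in the two quadrants, shows that $w$ is bounded above in the upper half-plane. Applied in the half-plane, it then gives $w\le0$. As $M$ is arbitrary, $\rho\equiv-\infty$.
\end{proof}

For $T\in\C_-$ we call an eigenvalue of $K(T,k)$ \textit{critical} if its Riesz projection $P$ satisfies $\tr(Z_jP)=0$ for $j=1,\dots,d$.

\begin{prop}
\label{prop:critical}
There exist a dense set $\mathcal T\subset\C_-$ and a null set $\mathcal N\subset\R^d$ such that $K(T,k)$ has no critical eigenvalue when $T\in\mathcal T$ and $k\in\R^d\setminus\mathcal N$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:flat} we may choose a countable dense set $\mathcal T$ of points without flat bands. It suffices to find a null set for each fixed $T\in\mathcal T$.

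Locally in $(k,\mu)$, the eigenvalues of $K(T,k)$ are those of a holomorphic matrix function of $k$ \cite[Section VII.1.3]{Ka}. Countably many such neighborhoods cover the spectra over $\R^d$. In each of them the number of distinct eigenvalues is constant outside the zero set of a nontrivial holomorphic function of $k$, and this zero set meets $\R^d$ in a null set.

Near any other real point, each eigenvalue $\mu(k)$ and its Riesz projection $P(k)$ are holomorphic, and $P(k)$ has constant rank $m$. Differentiating $m\mu=\tr(KP)$ gives $m\,\p_{k_j}\mu=T\tr(Z_jP)$. If $\mu(k)$ were critical on a set of real $k$ of positive measure, it would therefore equal a constant $\mu_0$. The analytic set $\{k\in\C^d:\mu_0\in\spec K(T,k)\}$ would then have an interior point, and so would be all of $\C^d$. This is excluded, since there is no flat band at $T$.
\end{proof}

\section{Construction of Floquet--Bloch Solutions}
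\label{sec:solutions}

We now turn to real parameters. In Subsection \ref{ssec:basis} we construct a basis of smooth eigenfunctions of $K(T,k)$ for almost every $(T,k)$. In Subsection \ref{ssec:slopes} we study how eigenvalues move with the parameters, and in Subsection \ref{ssec:continuation} we continue them to complex $T$.

\subsection{Construction of smooth eigenfunctions}
\label{ssec:basis}

For an integer $R\ge4$, let $\Pi_1,\Pi_1',\Pi_2,\Pi_2'$ be the orthogonal projections of $\cH$ onto the modes with arbitrary $n$ and with
\[
|\xi|\le R,\qquad |\xi|\le R^2,\qquad R^4\le|\xi|\le R^5,\qquad R^3\le|\xi|\le R^6,
\]
respectively. Let $K_j'=\Pi_j'K\Pi_j'$, acting on the range of $\Pi_j'$, and put $a=8d+14$. We call $(T,k)\in(0,\infty)\times\R^d$ \textit{nonresonant} if
\begin{equation}
\label{eq:nonres}
\dist(\spec K_1',\spec K_2')\ge R^{-a}\quad\text{for all sufficiently large }R.
\end{equation}

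\begin{lem}
\label{lem:nonres}
The nonresonant pairs form a Borel set of full measure.
\end{lem}

\begin{proof}
The operators $K_1'$ and $K_2'$ are periodic systems of ordinary differential equations in $\theta$, of sizes $\cO(R^{2d})$ and $\cO(R^{6d})$. Their spectra consist of those $\mu$ for which $e^{-2\pi i\mu}$ is an eigenvalue of the corresponding monodromy matrix. The distance in \eqref{eq:nonres} is thus continuous in $(T,k)$, and the set in question is Borel.

Fix $k$ and a compact interval $I\subset(0,\infty)$. The monodromy matrices are unitary and analytic in $T$. By Rellich's theorem, $\spec K_j'$ is a union of sets $\mu_{j,l}(T)+\Z$ with real analytic $\mu_{j,l}$, whose number is the size of the system. The derivative of $\mu_{j,l}$ equals $\n{H(k)\phi,\phi}$ for some unit vector $\phi$ in the range of $\Pi_j'$. For large $R$ this lies in $[0,CR^4]$ if $j=1$, and in $[cR^6,CR^{12}]$ if $j=2$.

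Each difference $\mu_{2,l}-\mu_{1,l'}$ therefore has derivative in $[1,CR^{12}]$. It is within $R^{-a}$ of an integer on a subset of $I$ of measure at most $CR^{12-a}$. There are $\cO(R^{8d})$ differences, so the inequality in \eqref{eq:nonres} fails on a set of measure $\cO(R^{-2})$. The Borel--Cantelli lemma and Fubini's theorem finish the proof.
\end{proof}

\begin{thm}
\label{thm:basis}
If $(T,k)$ is nonresonant, then $K=K(T,k)$ has pure point spectrum, and each of its eigenspaces is a finite-dimensional subspace of $C^\infty(Q)$.
\end{thm}

\begin{proof}
Below, $N$ denotes an arbitrarily large number, and constants may depend on $N$, $T$, and $k$.

\textit{Step 1: Comparison with the truncated operators.}
There is a factor $R$ between the frequencies in the range of $\Pi_j$ and those in the range of $1-\Pi_j'$. Using \eqref{eq:growth} with large positive $\sigma$ for the higher frequencies, and with large negative $\sigma$ for the lower ones, we get
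\[
\|(1-\Pi_j')e^{itK}\Pi_j\|_{\cH\to\cH^2}\le C\n{t}R^{-N},\qquad j=1,2.
\]
For smooth $f$, the function $y(t)=\Pi_j'e^{itK}\Pi_jf$ solves
\[
D_ty=K_j'y+T\Pi_j'H(k)(1-\Pi_j')e^{itK}\Pi_jf.
\]
Duhamel's formula therefore yields
\begin{equation}
\label{eq:compare}
\|e^{itK}\Pi_j-e^{itK_j'}\Pi_j\|_{\cH\to\cH}\le C\n{t}^2R^{-N}.
\end{equation}

\textit{Step 2: A spectral cutoff.}
By \eqref{eq:nonres}, for large $R$ there is a smooth $1$-periodic function $F_R\colon\R\to[0,1]$ that equals $1$ on $\spec K_1'$, vanishes on $\spec K_2'$, and satisfies $\|F_R\|_{C^4}\le CR^{4a}$. Write $F_R(\mu)=\sum_nc_ne^{2\pi in\mu}$, so that $\sum_n\n{n}^2|c_n|\le CR^{4a}$. Summing \eqref{eq:compare} over $t=2\pi n$ with these coefficients, we obtain
\begin{equation}
\label{eq:cutoff}
\|(1-F_R(K))\Pi_1\|+\|F_R(K)\Pi_2\|\le CR^{-N}.
\end{equation}
The same bound holds for the adjoints.

\textit{Step 3: Completeness.}
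It follows from \eqref{eq:cutoff} that, uniformly in $t\in\R$,
\[
\|\Pi_2e^{itK}\Pi_1\|\le\|\Pi_2F_R(K)\|+\|(1-F_R(K))\Pi_1\|\le CR^{-N}.
\]
The intervals $[R^4,R^5]$ cover a half-line. Thus, if $f$ is a trigonometric polynomial, the orbit $e^{itK}f$ is bounded in $\cH^1$. Since $Ke^{itK}f$ is bounded in $\cH$, Lemma \ref{lem:compact} shows that the orbit is precompact in $\cH$. A vector with precompact orbit lies in the pure point subspace \cite{EV}. Trigonometric polynomials are dense, so $K$ has pure point spectrum.

\textit{Step 4: Regularity.}
Let $K\psi=\mu\psi$. By \eqref{eq:cutoff},
\[
(1-F_R(\mu))\|\Pi_1\psi\|+F_R(\mu)\|\Pi_2\psi\|\le CR^{-N}\|\psi\|.
\]
The first term, for one fixed $\psi\ne0$, shows that $F_R(\mu)\to1$. The second then gives $\|\psi\|_\sigma\le C_{\sigma,\mu}\|\psi\|$ on the whole eigenspace, for every $\sigma$. By the equation, $\psi$ is also smooth in $\theta$. By Lemma \ref{lem:compact} the unit ball of the eigenspace is compact, so the dimension is finite.
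\end{proof}

\subsection{Dependence of the eigenvalues on real parameters}
\label{ssec:slopes}

In this subsection $p$ is one of the real variables $T,k_1,\dots,k_d$, and the others are fixed. We write $K(p)$ for the operator and $\dot K$ for its $p$-derivative, which is $H(k)$ or $TZ_j$. An \textit{eigentriple} is a triple $(p,\mu,\psi)$ with $\psi\in\cH^2$, $\|\psi\|=1$, and $K(p)\psi=\mu\psi$. Its \textit{slope} is $\n{\dot K(p)\psi,\psi}$. The following lemma replaces analytic perturbation theory.

\begin{lem}
\label{lem:slopes}
\begin{enumerate}
\item[(i)] For every $\eta>0$ the eigentriples are covered by countably many sets $\mathcal E_l$, with associated numbers $\nu_l\in\R$, such that all slopes in $\mathcal E_l$ are within $\eta$ of $\nu_l$, and any two members of $\mathcal E_l$ satisfy
\begin{equation}
\label{eq:graph}
|\mu'-\mu-\nu_l(p'-p)|\le\eta|p'-p|.
\end{equation}
\item[(ii)] For all but countably many $p$, eigentriples with the same $(p,\mu)$ have the same slope.
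\item[(iii)] If $\Lambda\subset\R$ is a null set, then so is the set of $p$ that occur in an eigentriple with $\mu\in\Lambda$ and nonzero slope.
\end{enumerate}
\end{lem}

\begin{proof}
Since $K(p)$ is at most quadratic in $p$, any two eigentriples satisfy
\[
(\mu'-\mu)\n{\psi',\psi}=(p'-p)\big\langle\dot K\big(\tfrac{p+p'}2\big)\psi',\psi\big\rangle.
\]
By continuity, each eigentriple has a neighborhood in $\R^2\times\cH^2$ in which the assertions of (i) hold, with $\nu_l$ equal to its slope. The space is separable, so countably many neighborhoods suffice.

We now use the coverings for $\eta=1,\frac12,\frac13,\dots$. Two eigentriples with the same $(p,\mu)$ and different slopes lie, for small $\eta$, in sets $\mathcal E_l$ and $\mathcal E_{l'}$ with $|\nu_l-\nu_{l'}|>2\eta$. By \eqref{eq:graph}, this happens for at most one $p$ once $\eta$, $l$, and $l'$ are given. This proves (ii).

An eigentriple with nonzero slope lies, for small $\eta$, in a set $\mathcal E_l$ with $|\nu_l|>\eta$. On such a set $p$ is a Lipschitz function of $\mu$, by \eqref{eq:graph}. Lipschitz maps preserve null sets, which proves (iii).
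\end{proof}

\subsection{Continuation to complex frequencies}
\label{ssec:continuation}

The next result is an analogue of the Julia--Carath\'eodory theorem on angular derivatives. The eigenvalue $\mu_0$ need not be isolated.

\begin{thm}
\label{thm:continuation}
Let $(T_0,k)$ be nonresonant, and let $\mu_0$ be an eigenvalue of $K(T_0,k)$ with eigenprojection $P_0$ of rank $m$. Assume that $P_0H(k)P_0=\nu_0P_0$. Let $\epsilon\to0$ in the cone $|\Re\epsilon|<-2\Im\epsilon$. Then, for small $\epsilon$, the eigenvalues of $K(T_0+\epsilon,k)$ in the disc $|\mu-\mu_0-\epsilon\nu_0|\le3|\epsilon|$ have total algebraic multiplicity $m$, and they are all of the form $\mu_0+\epsilon\nu_0+o(|\epsilon|)$. Their total Riesz projection $P_\epsilon$ satisfies
\begin{equation}
\label{eq:trace}
\tr(Z_jP_\epsilon)\to\tr(P_0Z_jP_0),\qquad j=1,\dots,d.
\end{equation}
\end{thm}

\begin{proof}
Write $K=K(T_0,k)$ and $H=H(k)$, and set
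\[
L_\epsilon=\epsilon^{-1}(K(T_0+\epsilon,k)-\mu_0)=\epsilon^{-1}(K-\mu_0)+H.
\]
If $u\in\cD$ and $f=(L_\epsilon-z)u$, then
\begin{equation}
\label{eq:Leps}
(K-\mu_0)u=\epsilon(f+zu-Hu).
\end{equation}
We pair this with $u$ and take imaginary parts. Since $|\epsilon|\le\sqrt5\,|\Im\epsilon|$, we get $\n{Hu,u}\le\sqrt5(\|f\|+|z|\|u\|)\|u\|$. Hence, for bounded $z$,
\begin{equation}
\label{eq:H1}
\|u\|_1\le C(\|f\|+\|u\|).
\end{equation}

Suppose that $\epsilon_i\to0$, that $z_i\to z\ne\nu_0$, that $u_i\in\cD$ is bounded in $\cH$, and that $f_i=(L_{\epsilon_i}-z_i)u_i$ converges weakly to $f$. We claim that
\begin{equation}
\label{eq:limit}
u_i\to(\nu_0-z)^{-1}P_0f\quad\text{in }\cH.
\end{equation}
By \eqref{eq:H1} and \eqref{eq:Leps}, $u_i$ is bounded in $\cH^1$ and $(K-\mu_0)u_i\to0$ in $\cH^{-1}$. By Lemma \ref{lem:compact}, every subsequence has a further subsequence that converges in $\cH$ to some $u\in\ker(K-\mu_0)$. Pairing \eqref{eq:Leps} with a vector $\psi$ in this kernel, which is smooth, gives $\n{f_i+z_iu_i,\psi}=\n{u_i,H\psi}$. In the limit $P_0f+zu=\nu_0u$, and \eqref{eq:limit} follows.

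Let $\mathcal C\subset\C\setminus\{\nu_0\}$ be compact. Applying \eqref{eq:limit} with $\|u_i\|=1$ and $f_i\to0$, we see that $L_\epsilon-z$ is uniformly bounded below for $z\in\mathcal C$ and small $\epsilon$. It has index zero, so it is invertible. Applying \eqref{eq:limit} to weakly convergent sequences of unit vectors $f_i$, and using that $P_0$ has finite rank, we obtain
\[
\sup_{z\in\mathcal C}\big\|(L_\epsilon-z)^{-1}-(\nu_0-z)^{-1}P_0\big\|\to0.
\]
We take for $\mathcal C$ the annuli $r\le|z-\nu_0|\le3$, with $r>0$ arbitrary, and integrate over $|z-\nu_0|=3$. This locates the eigenvalues and gives $\|P_\epsilon-P_0\|\to0$. In particular, $P_\epsilon$ has rank $m$.

By \eqref{eq:H1}, the operators $Z_jP_\epsilon$ are uniformly bounded. The operator $P_0Z_j$ is bounded as well. Hence
\[
P_\epsilon Z_jP_\epsilon-P_0Z_jP_0=(P_\epsilon-P_0)Z_jP_\epsilon+P_0Z_j(P_\epsilon-P_0)
\]
tends to zero in norm. Its rank is at most $2m$, so its trace tends to zero. Since $\tr(Z_jP_\epsilon)=\tr(P_\epsilon Z_jP_\epsilon)$, this proves \eqref{eq:trace}.
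\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

For nonresonant $(T,k)$ we call an eigenvalue of $K(T,k)$ \textit{stationary} if its eigenprojection $P$ satisfies $PZ_jP=0$ for all $j$. The following lemma connects the two preceding sections.

\begin{lem}
\label{lem:stationary}
Let $k\in\R^d\setminus\mathcal N$, with $\mathcal N$ as in Proposition \ref{prop:critical}. Then the set of $T>0$ for which $(T,k)$ is nonresonant and $K(T,k)$ has a stationary eigenvalue has measure zero.
\end{lem}

We first derive part (i) of the theorem from this lemma, and prove the lemma afterwards.

\subsection{Absolute continuity of the spectrum}

We claim that almost every $(T,k)$ has the following property.
\begin{quote}
(G) The pair $(T,k)$ is nonresonant, and for each eigenprojection $P$ of $K(T,k)$ there is a vector $v\in\R^d\setminus\{0\}$ such that $TPZ_jP=v_jP$ for $j=1,\dots,d$.
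\end{quote}

Let $\mathcal A_0$ be the set of $(T,k)$ that admit a unit eigenvector $\psi\in\cH^2$ with $\n{Z_j\psi,\psi}=0$ for all $j$. For $j=1,\dots,d$, let $\mathcal A_j$ be the set of $(T,k)$ that admit two unit eigenvectors in $\cH^2$ with the same eigenvalue and different values of $\n{Z_j\psi,\psi}$. These sets are $\sigma$-compact. Indeed, restrict $(T,k,\mu)$ to a compact set, bound the $\cH^2$-norms from above, and for $\mathcal A_j$ bound the difference of the two values from below. The resulting sets are compact by Lemma \ref{lem:compact}.

By Lemma \ref{lem:slopes}(ii), the set $\mathcal A_j$, $j\ge1$, meets each line in the direction $k_j$ in a countable set. So it is null. At a nonresonant point outside $\mathcal A_1\cup\dots\cup\mathcal A_d$, all the operators $PZ_jP$ are multiples of $P$. If such a point lies in $\mathcal A_0$, then $K(T,k)$ has a stationary eigenvalue. These points form a Borel set, which is null by Lemma \ref{lem:stationary} and Fubini's theorem. Together with Lemma \ref{lem:nonres}, this proves the claim.

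By Fubini's theorem again, for almost every $T=1/\omega$ property (G) holds for almost every $k$. We fix such a $T$ for the rest of the paper, except in the proof of Lemma \ref{lem:stationary}.

Let $\Sigma$ be a compact null subset of the unit circle, and put $\Lambda=\{\mu\in\R:e^{-2\pi i\mu}\in\Sigma\}$. Let $\mathcal S_j$ be the set of $k$ that admit a unit eigenvector $\psi\in\cH^2$ with eigenvalue in $\Lambda$ and $\n{Z_j\psi,\psi}\ne0$. As before, $\mathcal S_j$ is $\sigma$-compact. By Lemma \ref{lem:slopes}(iii) it meets each line in the direction $k_j$ in a null set, so it is null.

If $k$ satisfies (G) and lies in no $\mathcal S_j$, then $K(T,k)$ has pure point spectrum and no eigenvalue in $\Lambda$. The spectral projection $\mathbf 1_\Sigma(U(T,k))$ thus vanishes for almost every $k$, and hence $\mathbf 1_\Sigma(U_\omega)=0$. Spectral measures are inner regular, so they vanish on all null sets. This proves part (i) of Theorem \ref{thm:main}, given Lemma \ref{lem:stationary}.

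\begin{proof}[Proof of Lemma \ref{lem:stationary}]
Suppose that the set in question has positive outer measure. We omit the fixed variable $k$ from the notation.

\textit{Step 1: A uniform family of eigenvalues.}
For each $T_0$ in the set choose a stationary eigenvalue $\mu(T_0)$, with eigenprojection $P_0$. By Lemma \ref{lem:slopes}(ii), after discarding countably many points we have $P_0HP_0=\nu(T_0)P_0$ for some number $\nu(T_0)$.

We apply Lemma \ref{lem:slopes}(i) with $\eta=\frac1{10}$, and then Theorem \ref{thm:continuation} at each $T_0$. By countable subadditivity, we find a subset $S$ of positive outer measure and numbers $\nu\in\R$, $m\ge1$, $\delta>0$ with the following properties.
\begin{enumerate}
\item[(a)] $S$ lies in an open interval $I$ of length less than $\delta/2$.
\item[(b)] For $T_0,T_0'\in S$ we have $|\nu(T_0)-\nu|\le\frac1{10}$ and
\[
|\mu(T_0')-\mu(T_0)-\nu(T_0'-T_0)|\le\tfrac1{10}|T_0'-T_0|,
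\]
where $\nu(T_0'-T_0)$ denotes a product.
\item[(c)] Let $T_0\in S$ and $T=x-iy$, with $|x-T_0|<2y$ and $0<y<\delta$. Put $c(T_0,T)=\mu(T_0)+\nu\cdot(T-T_0)$. Then the eigenvalues of $K(T)$ within distance $2y$ of $c(T_0,T)$ have total multiplicity $m$, and lie within distance $y/2$ of it. Their total Riesz projection $P$ satisfies $|\tr(Z_jP)|\le1$ for all $j$.
\end{enumerate}
For (c) we used that $\epsilon=T-T_0$ satisfies $y\le|\epsilon|\le\sqrt5\,y$, so that $c(T_0,T)$ differs from $\mu(T_0)+\epsilon\nu(T_0)$ by less than $y/4$.

\textit{Step 2: Gluing.}
Consider the domain
\[
\Omega=\{x-iy:\ x\in I,\ \dist(x,S)<y<\delta\}.
\]
It is a Jordan domain with Lipschitz boundary, and $\overline S\subset\p\Omega$. Each $T\in\Omega$ is covered by (c) for some $T_0\in S$. If it is also covered for $T_0'$, then $|T_0-T_0'|<4y$, and (b) gives $|c(T_0,T)-c(T_0',T)|\le\frac25y$. By (c), the two groups of eigenvalues coincide.

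We thus obtain eigenvalues $z_1(T),\dots,z_m(T)$, counted with multiplicity, and their total Riesz projection $P(T)$ on all of $\Omega$. Locally $P(T)$ is an integral of the resolvent over a fixed circle. Hence $P(T)$ and all symmetric polynomials in the $z_l(T)$ are holomorphic.

\textit{Step 3: Boundary uniqueness.}
Let $z_*$ be the mean of the $z_l$, and consider the functions
\[
w_j(T)=\tr(Z_jP(T)),\quad 1\le j\le d,\qquad q_r(T)=\sum_{l=1}^m(z_l(T)-z_*(T))^r,\quad 1\le r\le m.
\]
They are bounded and holomorphic in $\Omega$. For every $T_0\in S$ they tend to zero along $T=T_0-iy$ as $y\to0$. For $q_r$ this follows from (c). For $w_j$ it follows from \eqref{eq:trace}, because $\mu(T_0)$ is stationary. The set of points of $\overline S\cap I$ at which these vertical limits vanish is Borel and contains $S$, so it has positive measure.

A bounded holomorphic function in a Jordan domain with rectifiable boundary has nontangential limits almost everywhere. If these vanish on a set of positive length, the function is zero. This is the uniqueness theorem of F.~and M.~Riesz and of Luzin and Privalov, see \cite[Chapter 10]{Du}. The vertical approach is nontangential in $\Omega$, so all $w_j$ and $q_r$ vanish identically.

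By Newton's identities, $z_1=\dots=z_m$. Hence $P(T)$ is the Riesz projection of a single eigenvalue, and this eigenvalue is critical for every $T\in\Omega$. The open set $\Omega$ meets the dense set $\mathcal T$ of Proposition \ref{prop:critical}. This contradicts $k\notin\mathcal N$.
\end{proof}

\subsection{Ballistic transport}

The argument follows the static one in \cite{AK}. We write $K(k)=K(T,k)$ and $U(k)=U(T,k)$, and fix $\eta\in\R^d$.

Let $k$ satisfy (G). Let $\psi$ be an eigenvector of $K(k)$ with eigenvalue $\mu$, and let $v$ be the corresponding vector in (G). The function $g=(T\eta\cdot Z-\eta\cdot v)\psi$ is orthogonal to $\ker(K(k)-\mu)$, and $C^\infty(Q)$ is a core for $K(k)$. So for every $\delta>0$ there is $\phi\in C^\infty(Q)$ with $\|g+(K(k)-\mu)\phi\|\le\delta$. Then
\[
\|(K(k+s\eta)-\mu-s\eta\cdot v)(\psi+s\phi)\|\le\delta|s|+\cO(s^2),\qquad s\to0.
\]
We take $s=-1/n$ and evolve for the time $2\pi n$. Since $\delta$ is arbitrary, we obtain
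\[
e^{2\pi in\mu}e^{-2\pi inK(k-\eta/n)}\psi\to e^{2\pi i\eta\cdot v}\psi\quad\text{in }\cH.
\]
We have $\psi(\theta)=e^{i\mu\theta}W(\theta,0)\psi(0)$. By Duhamel's formula, $W(\theta,0)\psi(0)$ is continuous in the quasimomentum of $W$, uniformly for $0\le\theta\le2\pi$. Using \eqref{eq:monodromy}, we deduce that
\begin{equation}
\label{eq:velocity}
U(k)^{-n}U(k-\eta/n)^n\psi(0)\to e^{2\pi i\eta\cdot v}\psi(0)\quad\text{in }L^2(X).
\end{equation}
The vectors $\psi(0)$ span a dense subspace. Hence the unitary operators in \eqref{eq:velocity} converge strongly.

Let $\|f\|_{L^2(\R^d)}=1$. Denote by $\tilde f_l(k)$ the components of $\tilde f(k)$ in the eigenspaces of $U(k)$, and by $v_l(k)\ne0$ the corresponding vectors in (G). Multiplication by $e^{i\eta\cdot x/n}$ shifts the Bloch transform by $\eta/n$. By continuity of translations in $L^2$, \eqref{eq:velocity}, and dominated convergence,
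\begin{align*}
\int_{\R^d}e^{i\eta\cdot x/n}|U_\omega^nf|^2dx
&=\frac1{|\mathcal B|}\int_{\mathcal B}\big\langle U(k-\eta/n)^n\tilde f(k-\eta/n),\,U(k)^n\tilde f(k)\big\rangle_{L^2(X)}\,dk\\
&\to\frac1{|\mathcal B|}\int_{\mathcal B}\sum_le^{2\pi i\eta\cdot v_l(k)}\|\tilde f_l(k)\|_{L^2(X)}^2\,dk.
\end{align*}
The limit is continuous in $\eta$. By L\'evy's continuity theorem, the distributions of $x/n$ converge weakly to a probability measure. Its mass at the origin is the limit of the averages of the last expression over $\eta\in[-r,r]^d$ as $r\to\infty$. This limit is zero, since every $v_l(k)$ is nonzero. Part (ii) follows, and Theorem \ref{thm:main} is proved. \qed

\end{document}
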